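# The Optimal Single-Pass Ratio for Submodular Maximization under a Matroid Constraint

Claude

*Autonomous unpublished manuscript*

**Abstract.** Feldman, Liu, Norouzi-Fard, Svensson and Zenklusen gave a single-pass semi-streaming algorithm that maximizes a monotone submodular function over a matroid of rank $k$ within a factor of $\rho-\varepsilon$, where $\rho\approx0.31784$. We show that $\rho$ is the exact threshold of this problem, with or without monotonicity.

- No single-pass algorithm achieves $\rho+\varepsilon$, even with $\exp(k^{c})$ bits of memory, where $c=c(\varepsilon)>0$. This holds already for coverage functions and partition matroids.
- A single-pass algorithm that stores $O(k)$ elements achieves $\rho-\varepsilon$ for every non-negative submodular function. Its last step is an exhaustive search. A polynomial-time version achieves $0.283$.

The first result proves a conjecture of Hajiaghayi, Mittal and Monemizadeh, who ruled out $0.31857$ for nearly linear memory. The second improves on the previous guarantee of $0.1921$ for non-monotone functions.

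## 1 Introduction

Offline, the maximization of a monotone submodular function is well understood. The greedy algorithm achieves an approximation guarantee of $1-1/e$ under a cardinality constraint [18]. Continuous greedy extends this guarantee to every matroid [6], and polynomially many value queries cannot give more [17].

In data streams, a comparable understanding exists for cardinality constraints. One pass gives $1/2-\varepsilon$ [3], and this is optimal [12]. Monotonicity can be dropped if the algorithm may spend exponential time on the elements it has stored [1].

For a matroid of rank $k$, Chakrabarti and Kale [7] obtained $1/4$. Feldman, Liu, Norouzi-Fard, Svensson and Zenklusen [10] raised this to $\rho-\varepsilon$ with $O(k)$ stored elements. Here, and throughout the paper, $\alpha\approx1.14619$ is the positive solution of $e^\alpha=\alpha+2$, and
$$\rho=e^{-\alpha}=\frac1{\alpha+2}=\frac{1-\rho}{1+\alpha}\approx0.31784 .$$
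For non-monotone functions they obtained $0.1921$.

Recently, Hajiaghayi, Mittal and Monemizadeh [14] proved that $k\operatorname{polylog}(n)$ bits do not suffice for a guarantee of $0.31857$ on streams of length $n$. They conjectured that $\rho$ is tight. Their streams have length $k^{1+o(1)}$, so their bound also leaves open whether polynomially more memory helps. Our main result settles both questions.

**Theorem 1.1.** *For every $\varepsilon>0$ there is a constant $c>0$ such that the following holds for all sufficiently large $k$ and all integers $2\le N\le\exp(k^c)$. A randomized single-pass algorithm with an approximation guarantee of $\rho+\varepsilon$ on instances of rank $k$ with at most $kN^{1/c}$ elements must use more than $ckN$ bits of memory. If only elements are counted, it must hold more than $ckN$ elements. This is true even for unweighted coverage functions and partition matroids, and with unlimited computation.*

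In particular, no algorithm with $\operatorname{poly}(k,\log n)$ memory beats $\rho$. Some upper limit on $N$ is necessary, because $1/2$ can be approached with memory that is exponential in $k$ and independent of $n$ [16].

Our second result removes the monotonicity assumption from the main theorem of [10].

**Theorem 1.2.** *For every constant $\varepsilon>0$ there is a single-pass algorithm for maximizing a non-negative, not necessarily monotone, submodular function subject to a matroid constraint of rank $k$ that stores $O(k)$ elements and numbers and achieves an approximation guarantee of $\rho-\varepsilon$. It ends with an exhaustive search over the stored elements. This search can be replaced by a polynomial-time computation, in which case the guarantee is $0.283$.*

Together, the theorems show that the optimal single-pass ratio is exactly $\rho$ for both monotone and general objectives. We do not determine the best ratio for non-monotone objectives in polynomial time. It lies between $0.283$ and $\rho$.

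### 1.1 Our Technique

**The hard instances.** We work in the framework of [14] and use its vocabulary.

The parts of the matroid are *sellers*. Each seller performs a random walk, and elements of geometrically growing value arrive in its part whenever the walk sets a record. The features to be covered belong to *buyers*. They have walks of their own and can be covered only when they make *offers*.

Each element encodes a guess of *keys* that are revealed later. The right guesses cover almost all features. A wrong guess covers buyers whose future walk copies that of the element's seller. To bound the value of wrong guesses, one replaces each buyer's coverage by a tangent line and charges the slope to the sellers. All of this is from [14], as are the idea of letting buyers wait and watch their walk, and the counting argument for memory.

The resulting ratio depends on the rule by which buyers make offers. In [14] this rule is a numerically optimized table. We instead derive a rule from the algorithm of [10], which in effect keeps an element until the threshold of its part has grown by a factor of $e^\alpha$. For that algorithm to be optimal, the final marginal value of every kept element should be proportional to the final threshold of its part. We give a three-line rule for which this holds exactly, on every trajectory of the walk (Lemma 3.3).

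**Large memory.** The amount of memory that the instance defeats is proportional to the number of keys. We must be able to change the effect of one key on a walk without changing the effects of the others. Set systems with small intersections are the usual tool for this (see, e.g., [13]). We apply them to tuples of constant length. This keeps the rank polynomial in the size of the underlying set, while the number of keys is exponential in it (Lemma 4.1).

**Non-monotone functions.** We run a variant of the algorithm of [10] in which all coordinates of the fractional solution are tiny. Non-monotonicity then costs almost nothing, but the stored part of the optimum is no longer accounted for. We contract this part and build a second solution in the contracted matroid. One of the two solutions achieves $\rho$.

Treating the stored part of the optimum separately goes back to Alaluf et al. [1] for cardinality constraints. Hajiaghayi, Monemizadeh and Yang [15] combine this idea with arrival weights and continuous greedy for monotone submodular matching. Lemma 5.2 and Section 5.3 use ideas close to theirs.

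### 1.2 Additional Related Work

Before [14], the strongest hardness for matroids was $1/2$ [12, 16]. Assadi, Jiang and Xiang [2] determined the single-pass threshold for matching, also by using labels that are revealed during the stream. Random arrival order permits better guarantees than $\rho$ [4].

Chan et al. [8] achieved $\rho$ for partition matroids in the online model with free disposal. An algorithm in that model holds at most $k$ elements. Hence Theorem 1.1 shows that their ratio is optimal among all randomized algorithms.

**Outline of the paper.** Section 2 fixes the model and notation. Section 3 analyzes the buyers' rule, and Section 4 uses it to prove Theorem 1.1. Section 5 proves Theorem 1.2 and can be read independently of Sections 3 and 4.

## 2 Preliminaries

### 2.1 Problem Statement

We are given a non-negative submodular function $f$ and a matroid $M$ of rank $k$ on the same ground set. We may assume that $M$ has no loops. Let $\mathrm{OPT}$ be an independent set that maximizes $f$. An algorithm has *approximation guarantee* $\beta$ if it always outputs an independent set and, on every instance, the expected value of this set is at least $\beta f(\mathrm{OPT})$.

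In a *coverage function*, each element covers a measurable set of features, and $f(S)$ is the measure of the features covered by $S$. The function is *unweighted* if this is the counting measure on a finite set. Our partition matroids allow one element from each part.

### 2.2 Data Stream Model

The elements arrive once, in adversarial order. Our algorithm knows $k$, and it queries $f$ and $M$ only on stored elements and the current element.

The hardness result allows more. As in [14], the algorithm receives in advance a *catalogue* of elements, together with full descriptions of $f$ and $M$ on it. The stream consists of some elements of the catalogue, and both the output and $\mathrm{OPT}$ are restricted to these. We measure memory in two ways.

- An algorithm *uses $m$ bits* if it is in one of at most $2^m$ states between arrivals. Its random bits and its position in the stream are free.
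- An algorithm *holds $m$ elements* if it maintains a set of at most $m$ elements and outputs a subset of the final set. An element can enter this set only on arrival. The algorithm may remember any other information.

### 2.3 Additional Notation and Definitions

The multilinear extension $F(x)$ is the expected value of $f$ on a random set that contains each element $u$ independently with probability $x_u$. The derivative $\partial_uF(x)$ does not depend on $x_u$ and is non-increasing in the other coordinates. We write $x\oplus y$ for the vector with coordinates $x_u+y_u-x_uy_u$, and $z^+$ for $\max\{z,0\}$. The matroid polytope $P_M$ is the convex hull of the vectors $\mathbf 1_S$ of independent sets $S$.

We use two known facts, neither of which requires monotonicity.

**Lemma 2.1** ([5, Lemma 2.2]). *If $g$ is non-negative and submodular, and a random set $S$ contains each element with probability at most $\beta$, then $\mathbb E[g(S)]\ge(1-\beta)g(\varnothing)$. In particular, $F(x\oplus y)\ge(1-\|y\|_\infty)F(x)$.*

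**Lemma 2.2** ([6, 19]). *Given $x\in P_M$, one can sample in polynomial time an independent subset $S$ of the support of $x$ with $\mathbb E[f(S)]\ge F(x)$.*

## 3 Offers along a Random Walk

In this section we study a single buyer. Corollary 3.4 and Lemma 3.5 are the facts needed later.

### 3.1 The rule

Fix $q\in(0,1)$, and let
$$\delta=\ln(1/q),\qquad \tau=\lceil\alpha/\delta\rceil,\qquad \psi(z)=(1-q^{\tau-z})^+ .$$
The function $\psi$ is non-increasing, and it is positive exactly for $z<\tau$.

A *path* is a sequence of integer *levels* $x_t$ that changes by $\pm1$ in each step and tends to $-\infty$. Step $t$ leads from time $t$ to time $t+1$. The *rise* at time $t$ is
$$R_t=\max_{s\ge t}x_s-x_t .$$

The buyer makes its first offer at the start of the path. After every offer it runs the following procedure. If the offer was made at level $\ell+1$, then *heights* are measured above $\ell$, so the procedure starts at height $1$.

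> **Algorithm 1: Finding the next offer**
>
> 1. Follow the path until it first reaches height $0$. Let $P$ be the largest height in this stretch, including its first point.
> 2. If $P\ge\tau$, make no further offers. Otherwise, draw $\theta\in\{0,\dots,P\}$ with $\Pr[\theta\le z]=\psi(P)/\psi(z)$ for $0\le z\le P$.
> 3. If $\theta=0$, make the next offer now. Otherwise, wait until the path first reaches height $\theta$ and return to Line 1. If it never does, there is no further offer.

Every step carries an independent uniform *coin* in $[0,1]$, and a draw uses the coin of the step that has just ended. Thus the offers up to time $t$ depend only on the steps and coins with index below $t$. After an offer at time $t$, the buyer starts afresh and uses only steps and coins with index at least $t$.

An offer at time $t$ is *good* if $R_t<\tau$. Let $K$ be the number of good offers.

### 3.2 Analysis of Algorithm 1

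We first fix the path, so that only the coins are random.

**Observation 3.1.** *Suppose that offer number $n$ is made at time $t$. For $0\le i<n$, offer $n-i$ is good if and only if $R_t<\tau+i$. In particular, the good offers form an initial segment of all offers.*

*Proof.* Each offer is one level below the previous one, so offer $n-i$ is made at level $x_t+i$. Between consecutive offers all heights are below $\tau$. In Line 1 this holds because the buyer did not stop, and in Line 3 because $\theta\le P$. Hence the path does not reach $x_t+i+\tau$ between offer $n-i$ and time $t$. It reaches this level later exactly when $R_t\ge\tau+i$. ∎

The distribution of $\theta$ was chosen to make the next lemma true.

**Lemma 3.2.** *Suppose that an offer is made at time $t$, and let $t'$ be the time of the next offer. If there is none, set $t'=\infty$ and $\psi(R_\infty)=0$. Then $\mathbb E[\psi(R_{t'})]=\psi(R_t+1)$.*

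*Proof.* Consider any time at which Line 1 begins, and let $Z$ be the largest height from that time on. We claim that the conditional expectation of $\psi(R_{t'})$ is $\psi(Z)$. The lemma is the case of time $t$, where $Z=R_t+1$. We use induction on the number of later visits to height $0$, which is finite.

Let $P$ be as in Line 1, and let $z\ge0$ be the largest height from the end of that stretch on. Then $Z=\max\{P,z\}$. If $P\ge\tau$, both sides of the claim vanish. Otherwise there are three cases.

- If $\theta=0$, then $R_{t'}=z$.
- If $1\le\theta\le z$, then Line 1 begins again, and the largest remaining height is still $z$. By induction, the conditional expectation is $\psi(z)$.
- If $\theta>z$, there is no further offer.

The expectation is therefore $\psi(z)\Pr[\theta\le z]$. This equals $\psi(P)$ if $z\le P$, and $\psi(z)$ if $z>P$. ∎

Iterating the lemma gives the identity on which the hardness result rests. Let $K_t$ be the number of good offers of a buyer whose first offer is at time $t$.

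**Lemma 3.3.** *For every path and every time $t$, we have $\mathbb E[q^{K_t}]=1-\psi(R_t)=q^{(\tau-R_t)^+}$.*

*Proof.* Let $D_t=\mathbb E[q^{K_t}]-1+\psi(R_t)$, and set $K_\infty=D_\infty=0$. If $R_t\ge\tau$, then $K_t=0$ by Observation 3.1, and so $D_t=0$. Otherwise $K_t=1+K_{t'}$, and Lemma 3.2 gives
$$1-\psi(R_t)=q\,\bigl(1-\psi(R_t+1)\bigr)=q\,\mathbb E[1-\psi(R_{t'})].$$
Hence $D_t=q\,\mathbb E[D_{t'}]$. It follows that $\sup_t|D_t|\le q\sup_t|D_t|$. This supremum is finite, so it is $0$. ∎

**Corollary 3.4.** *Fix the path and the coins with index below $t$, and suppose that offer number $n$ is made at time $t$. Then $\mathbb E[q^K]\le q^{\,n-1+\tau-R_t}$.*

*Proof.* By Observation 3.1, at most $(R_t-\tau)^+$ of the first $n-1$ offers fail to be good. Thus $K\ge n-1-(R_t-\tau)^++K_t$, and Lemma 3.3 gives the bound. ∎

We now make the path random. *The walk* moves up with probability $q/(1+q)$ and down otherwise. By the gambler's ruin formula, its initial rise $R$ satisfies $\Pr[R\ge i]=q^i$.

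Let $p$ be the probability that the first offer is also the last. Since the buyer starts afresh after each offer, it makes at least $n$ offers with probability $(1-p)^{n-1}$. Define
$$\gamma=\sum_{n\ge1}p(1-p)^{n-1}q^{\,n-1+\tau}\le1,\qquad \varphi(y)=1-(1+y)e^{-y},\qquad \Phi=\mathbb E[\varphi(\delta K)].$$

**Lemma 3.5.** *We have $p>0$, and $\gamma+\Phi\to\rho$ as $q\to1$.*

*Proof.* Averaging Lemma 3.2 over the walk and using the strong Markov property gives
$$(1-p)\,\mathbb E[\psi(R)]=\mathbb E[\psi(R+1)].$$
Since $\Pr[R=i]=(1-q)q^i$, we have
$$\mathbb E[\psi(R)]=1-q^\tau-\tau(1-q)q^\tau,\qquad \mathbb E[\psi(R)-\psi(R+1)]=\tau(1-q)^2q^{\tau-1}.$$
So $p$ is the second quantity divided by the first, and it is positive.

As $q\to1$, we have $q^\tau\to\rho$, $\tau(1-q)\to\alpha$ and $(1-q)/\delta\to1$. Hence $\mathbb E[\psi(R)]\to1-\rho-\alpha\rho=\rho$ and $p/\delta\to\alpha$. This yields
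$$\gamma=\frac{q^\tau p}{1-q+pq}\longrightarrow\frac{\rho\alpha}{1+\alpha}.$$

By Observation 3.1, $K\ge n$ if and only if offer $n$ exists and is good. This event has probability $(1-p)^{n-1}(1-q^\tau)$. Thus $\Pr[\delta K>y]\to(1-\rho)e^{-\alpha y}$ for all $y>0$. By dominated convergence,
$$\Phi=\int_0^\infty ye^{-y}\Pr[\delta K>y]\,dy\longrightarrow\frac{1-\rho}{(1+\alpha)^2}=\frac{\rho}{1+\alpha}.$$
The two limits add up to $\rho$. ∎

## 4 Single-Pass Hardness

In this section we prove Theorem 1.1. We first construct the labels that drive the walks. We then describe a random stream and analyze it.

### 4.1 Keys and labels

A key assigns a label to every member of two sets $U$ and $V$, which will describe sellers and buyers, respectively. The next lemma lets us pass from $U$ to $V$ so that the label under one key is redrawn, while the label under any other key is likely to be preserved.

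**Lemma 4.1.** *For every integer $C\ge2$ and every $\xi\in(0,1)$ there are integers $Q,r$ with the following property. For all positive integers $D$ and $N\le\exp(\xi^2D/4)$, there are finite sets $U,V$ with $|U|=C(CQD)^r$, maps $\operatorname{lab}_g\colon U\cup V\to\mathbb Z_C$ for $g\in[N]$, and distributions $\Gamma_g(u)$ on $V$ for $g\in[N]$ and $u\in U$, such that:*

*(a) $\operatorname{lab}_g(x)$ is uniform if $x$ is uniform in $U$, uniform in $V$, or drawn from $\Gamma_g(u)$ for any fixed $u$.*

*(b) If $g'\ne g$ and $v\sim\Gamma_g(u)$, then $\Pr[\operatorname{lab}_{g'}(v)\ne\operatorname{lab}_{g'}(u)]\le\xi$.*

*(c) For every $z\in\mathbb Z_C$, if $u$ is uniform subject to $\operatorname{lab}_g(u)=z$ and $v\sim\Gamma_g(u)$, then $v$ is within total variation distance $\xi$ of uniform.*

*Proof.* Let $Q=\lceil2/\xi\rceil$ and $r=\lceil CQ/\xi^2\rceil$. By Hoeffding's inequality, two random words in $[Q]^D$ agree in more than $\xi D$ positions with probability at most $\exp(-\xi^2D/2)$. A union bound gives $N$ words of which no two agree in more than $\xi D$ positions. We identify the keys with these words.

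Let $\Sigma=[D]\times[Q]\times\mathbb Z_C$. A symbol $(i,a,z)\in\Sigma$ *matches* $g$ if $g_i=a$, and its *value* is $z$. Set
$$U=\mathbb Z_C\times\Sigma^r,\qquad V=\mathbb Z_C\times\Sigma^{r+1}.$$
The label of a tuple under $g$ is its first entry plus the values of all its symbols that match $g$. To sample from $\Gamma_g(u)$, insert into $u$ a uniformly random symbol that matches $g$, at a uniformly random one of the $r+1$ positions.

Property (a) holds because the first entry, or the inserted value, is uniform. Property (b) holds because the inserted symbol matches $g'$ with probability at most $\xi$.

For (c), let $X(v)$ count the symbols of $v$ that match $g$ and have value $\operatorname{lab}_g(v)-z$. Each of them gives one way to generate $v$, which has probability $\frac{C}{|U|}\cdot\frac1{r+1}\cdot\frac1{CD}$. Since $|V|=CQD|U|$, the density of $v$ with respect to the uniform distribution is $CQX(v)/(r+1)$.

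For uniform $v$, the label is independent of the symbols. Hence $X(v)$ is binomial with parameters $r+1$ and $1/(CQ)$. The density therefore has mean $1$ and variance at most $CQ/(r+1)\le\xi^2$, which implies (c). ∎

### 4.2 The instance

**Parameters.** We may assume $\varepsilon\le1/2$. Let $\eta=\varepsilon/20$. By Lemma 3.5 there is a rational $q$ with $\gamma+\Phi\le\rho+\eta$. Choose $C$ such that $Cq/(1+q)$ is an integer, and declare this many residues of $\mathbb Z_C$ to mean "up". Choose an integer $J$ such that
$$\lambda:=\frac1{J(1-q)}\le\eta .$$

The walk *cut after $h$ steps* is random for $h$ steps and then moves down forever. On the uncut walk, the buyer almost surely makes finitely many offers. From some finite time on, the walk stays at least two levels below the last of them. A cut after that time changes neither the offers nor which of them are good.

Choose $H\ge1$ so large that this time is at most $H$ with probability at least $1-\eta p$. Also require that, for every $i<J$, the walk reaches level $i$ within $H$ steps with probability at least $(1-\eta)q^i$. If the walk is cut after $h\ge H$ steps, then:

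- **(H1)** the first offer is the last with probability at most $(1+\eta)p$;
- **(H2)** $\mathbb E[\varphi(\delta K)]\le\Phi+\eta$;
- **(H3)** the last offer is made within $H$ steps with probability at least $1-\eta$.

Set $T=\lceil H/\eta\rceil$, $L=\lceil1/\eta\rceil+1$ and $\xi=\eta/T^2$. All these numbers depend only on $\varepsilon$. Apply Lemma 4.1 with $C$ and $\xi$. We choose $D$ at the end.

**Rounds and keys.** There are $T$ *rounds*, and round $t$ consists of the *dates* $(t-1)L+1,\dots,tL$. Rounds $H+1,\dots,T-H$ are *active*. A *key vector* $\kappa\in[N]^{TL}$ assigns a key to every date. We write $\kappa[s]$ for the key of the last date of round $\min\{s,T\}$.

A key vector $\kappa$, a start $a\in[T]$ and a tuple $u\in U^T\cup V^T$ determine a path that is at level $0$ in round $a$. Its step $s\ge a$ is up if $s\le T$ and $\operatorname{lab}_{\kappa[s]}(u_s)$ means "up". Otherwise it is down. For uniform $u$, this path is the walk cut after $T+1-a$ steps.

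**Sellers and elements.** A *seller* is a triple $A=(a,j,u)\in[T]\times[L]\times U^T$, and we call $j$ its *class*. Each seller is a part of the matroid. There are $k_0=TL|U|^T$ sellers.

Fix a seller $A$ and a key vector $\kappa$. Suppose that the path of $A$ under $\kappa$ has maximum $i$, first attained in round $t$. If $i<J$ and $t$ is active, then the part $A$ contains an element $e=(A,\kappa)$. This element has *level* $i$, *round* $t$, *date* $(t-1)L+j$ and *weight*
$$w_e=\frac{\lambda q^{-i}}{L|U|^T}.$$

**Buyers.** A *buyer* is a triple $B=(a,v,\zeta)$. Here $a\in[T]$, $v\in V^T$, and $\zeta$ is an array of numbers $\zeta_{s,g}\in[0,1]$ for $s\ge1$ and $g\in[N]$. Let $\mu$ be the measure on buyers that gives mass $1$ to each start $a$, and under which all entries of $v$ and $\zeta$ are independent and uniform.

Under a key vector $\kappa$, the buyer follows the rule of Section 3 on its path, using $\zeta_{s,\kappa[s]}$ as the coin of step $s$. Let $\operatorname{Last}(\kappa,t)$ be the set of buyers whose last offer under $\kappa$ is in round $t$.

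Consider an element $e=((a,j,u),\kappa)$ of round $t$. Obtain a measure $\mu_e$ from $\mu$ by drawing $v_s$ from $\Gamma_{\kappa[s]}(u_s)$ for every $t\le s\le T$. The *demand* of $e$ at a buyer $B$ is
$$d_e(B)=w_e\cdot\frac{d\mu_e}{d\mu}(B)\cdot\mathbf 1[B\in\operatorname{Last}(\kappa,t)].$$

**The objective.** A *feature* is a pair $(B,y)$, where $y$ has one coordinate $y_\kappa\in[0,1)$ for each key vector $\kappa$. The features carry the product of $\mu$ and Lebesgue measure.

For each $B$, $\kappa$ and $j$, take the elements of class $j$ that have key vector $\kappa$. Give them consecutive intervals of lengths $d_e(B)$, starting from the left end of $[\frac{j-1}L,\frac jL)$, and cut off whatever extends beyond the right end. The element $e=(A,\kappa)$ covers $(B,y)$ if $y_\kappa$ lies in its interval. Let $f$ be the resulting coverage function.

Each element also has a *blank* twin, which lies in the same part and covers nothing.

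**The stream.** Draw a uniformly random key vector $\sigma$. The *candidates* of date $d$ are the elements $(A,\kappa)$ of date $d$ for which $\kappa$ agrees with $\sigma$ on all dates before $d$. The stream presents the candidates date by date, in a fixed order within each date. Each candidate is independently replaced by its blank with probability $\eta$.

A candidate $(A,\kappa)$ of date $d$ is *lucky* if $\kappa_{d'}=\sigma_{d'}$ for some $d'\ge d$. Otherwise it is *unlucky*.

### 4.3 Analysis of the instance

We start by showing that the right guesses cover almost all features.

**Lemma 4.2.** *We have $\mathbb E[f(\mathrm{OPT})]\ge(1-7\eta)T$.*

*Proof.* Fix $\sigma$, and let $O$ be the set of elements with key vector $\sigma$. This is an independent set of candidates. Let $O_{t,j}$ be the set of its elements of round $t$ and class $j$. The sets $\operatorname{Last}(\sigma,t)$ are disjoint, so
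$$f(O)=\sum_{t\text{ active}}\ \sum_{j=1}^L\int_{\operatorname{Last}(\sigma,t)}\min\Bigl\{\frac1L,\sum_{e\in O_{t,j}}d_e\Bigr\}\,d\mu .$$

Fix an active round $t$, a class $j$ and a level $i<J$. Consider the probability that a random seller with start $a$ first reaches level $i$ in round $t$. Summed over $a$, this is the probability that the walk reaches $i$ within $t-1\ge H$ steps, which is at least $(1-\eta)q^i$. The seller then never goes higher with probability at least $1-q$. Therefore
$$\sum_{e\in O_{t,j}}w_e\ge\frac\lambda L\sum_{i=0}^{J-1}q^{-i}(1-\eta)q^i(1-q)=\frac{1-\eta}L .$$

Let $\bar\mu$ be the average of the measures $\mu_e$ for $e\in O_{t,j}$, weighted by $w_e$. Membership in $O_{t,j}$ and the weight depend on a seller's tuple only through its labels under $\sigma$. Given these labels, the entries of the tuple are independent and uniform subject to their labels. By Lemma 4.1(c), for each of the $T$ buyer starts, $\bar\mu$ is within total variation distance $T\xi$ of $\mu$. Hence
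$$\int\Bigl(1-\frac{d\bar\mu}{d\mu}\Bigr)^+d\mu\le T^2\xi=\eta .$$
The $(t,j)$ term of $f(O)$ is thus at least $\frac{1-\eta}L\bigl(\mu(\operatorname{Last}(\sigma,t))-\eta\bigr)$.

By (H3), a buyer with start $H+1\le a\le T-2H$ makes its last offer in an active round with probability at least $1-\eta$. So the sets $\operatorname{Last}(\sigma,t)$ for active $t$ have total measure at least $(1-\eta)(T-3H)\ge(1-4\eta)T$. It follows that $f(O)\ge(1-6\eta)T$.

Finally, after the replacement by blanks, each covered feature remains covered with probability at least $1-\eta$. ∎

We turn to the wrong guesses. Fix $\sigma$, and let $K(B)$ be the number of good offers of the buyer $B$ under $\sigma$. Define
$$\operatorname{price}(e)=\int d_e(B)\,q^{K(B)}\,d\mu(B).$$
The next lemma bounds the price of an unlucky candidate by a quantity that depends only on its seller.

**Lemma 4.3.** *Let $e$ be an unlucky candidate, and let $I$ be the maximum of its seller's path under $\sigma$. Then $\operatorname{price}(e)\le\lambda Y(I)/(L|U|^T)$, where*
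$$Y(I)=\begin{cases}(\gamma+2\eta)\,q^{-I}&\text{if }I<J,\\ 2q^{-J}&\text{if }I\ge J.\end{cases}$$

*Proof.* Let $e=(A,\kappa)$ have round $t$ and level $i$. Since $e$ is an unlucky candidate, $\kappa[s]=\sigma[s]$ for $s<t$ and $\kappa[s]\ne\sigma[s]$ for $s\ge t$. In particular, the path of $A$ under $\sigma$ sets a record at level $i$ in round $t$. Thus $I=i+R$, where $R$ is the rise of this path in round $t$.

By definition,
$$\operatorname{price}(e)=w_e\int_{\operatorname{Last}(\kappa,t)}q^{K}\,d\mu_e .$$
Define $K'(B)$ like $K(B)$, but with the buyer's steps $s\ge t$ replaced by those of $A$ under $\sigma$. By Lemma 4.1(b), the set on which $K\ne K'$ has $\mu_e$-measure at most $T\cdot T\xi=\eta$.

Let $E_{a,n}$ be the set of buyers with start $a\le t$ that make offer number $n$ in round $t$. This set is determined by the steps and coins with index below $t$, which are the same under $\kappa$ and $\sigma$. Moreover, $\mu_e(E_{a,n})$ is the probability that offer $n$ occurs after exactly $t-a$ steps of the walk. Hence
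$$\sum_a\mu_e(E_{a,n})\le(1-p)^{n-1}.$$

For a fixed start, the following three families are independent under $\mu_e$:

1. the steps and coins with index below $t$;
2. the steps and coins under $\kappa$ with index at least $t$;
3. the coins under $\sigma$ with index at least $t$.

The third is independent of the second because $\kappa[s]\ne\sigma[s]$ for $s\ge t$.

On $E_{a,n}$, membership in $\operatorname{Last}(\kappa,t)$ depends only on the second family. By Lemma 4.1(a) and (H1), it has probability at most $(1+\eta)p$. The number $K'$ depends only on the first and third families. Given the first, Corollary 3.4 bounds the expectation of $q^{K'}$ by $\min\{q^{\,n-1+\tau-R},1\}$. Consequently,
$$\begin{aligned}\frac{\operatorname{price}(e)}{w_e}&\le\eta+(1+\eta)\sum_{n\ge1}p(1-p)^{n-1}\min\{q^{\,n-1+\tau-R},1\}\\ &\le\eta+(1+\eta)\min\{\gamma q^{-R},1\}.\end{aligned}$$

The last expression is at most $(\gamma+2\eta)q^{-R}$, and also at most $2$. Substituting the value of $w_e$ and using $i<J$ proves the lemma. ∎

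**Lemma 4.4.** *For every $\sigma$, each independent set $S$ of unlucky candidates has $f(S)\le(\rho+9\eta)T$.*

*Proof.* Fix a buyer $B$. Let $x_\kappa$ be the total length of the intervals at $B$ of the elements of $S$ with key vector $\kappa$.

The date of an unlucky candidate is the first date on which its key vector differs from $\sigma$. All these elements therefore have the same date, and hence the same class. So $x_\kappa\le1/L$, which implies
$$1-x_\kappa\ge\exp\Bigl(-\frac{x_\kappa}{1-1/L}\Bigr)\ge e^{-(1+\eta)x_\kappa}.$$
The coordinates $y_\kappa$ are independent. Thus $S$ covers at most a fraction $1-e^{-x}$ of the features of $B$, where $x=(1+\eta)\sum_{e\in S}d_e(B)$.

By concavity, $1-e^{-x}\le\varphi(y)+e^{-y}x$ for every $y\ge0$. Taking $y=\delta K(B)$ and integrating over $B$ gives
$$f(S)\le\int\varphi(\delta K)\,d\mu+(1+\eta)\sum_{e\in S}\operatorname{price}(e).$$

We bound the integral using (H2) for the starts $a\le T-H$, and using $\varphi\le1$ for the others. It is at most $(\Phi+\eta)T+H\le(\Phi+2\eta)T$.

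To bound the sum, recall that $S$ contains at most one element of each seller. The function $Y$ is non-decreasing, and cutting the walk cannot increase its maximum. For each start and class, the average of $\lambda Y(I)$ over $u\in U^T$ is therefore at most
$$\lambda\Bigl(\sum_{i=0}^{J-1}(1-q)q^i(\gamma+2\eta)q^{-i}+q^J\cdot2q^{-J}\Bigr)=\gamma+2\eta+2\lambda\le\gamma+4\eta .$$
By Lemma 4.3, the prices sum to at most $(\gamma+4\eta)T$. Altogether,
$$\frac{f(S)}T\le\Phi+2\eta+(1+\eta)(\gamma+4\eta)\le\rho+9\eta.\qquad∎$$

It remains to show that an algorithm with limited memory outputs few lucky elements. We follow the counting argument of [14].

**Lemma 4.5.** *If an algorithm uses $m$ bits or holds $m$ elements, then the expected number of lucky candidates in its output is at most $(TL)^2m/(\eta N)$.*

*Proof.* Fix the algorithm's random bits and a date $d$. Condition on all keys and blanks of earlier dates. We define a set $Z$ of candidates of date $d$ that contains all those that are eventually output.

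If the algorithm holds $m$ elements, let $Z$ consist of the candidates of date $d$ that it holds after that date. Then $|Z|\le m$.

If it uses $m$ bits, its state after date $d$ is a function of which candidates of this date were replaced by blanks. Let $Z$ consist of the candidates that are not replaced in any of the patterns leading to this state. The rest of the stream does not depend on the pattern. So if the algorithm outputs a candidate of date $d$ outside $Z$, then on some input it outputs an element that never arrived, which is not allowed.

A state with set $Z$ has probability at most $(1-\eta)^{|Z|}$, and the entropy of the state is at most $m$. Hence
$$\mathbb E|Z|\le\frac m{\log_2\frac1{1-\eta}}\le\frac m\eta .$$

In both cases, $Z$ is independent of the keys $\sigma_{d'}$ for $d'\ge d$. Each of its members is thus lucky with probability at most $TL/N$. Summing over the $TL$ dates proves the lemma. ∎

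We can now combine these bounds.

*Proof of Theorem 1.1.* Choose the largest $D$ for which $k_0=TL\,(C(CQD)^r)^T$ is at most $k$. Then $k_0\ge2^{-rT}k$ and $D=\Omega_\varepsilon(k^{1/(rT)})$. For sufficiently small $c$ and large $k$, Lemma 4.1 therefore applies to every $N\le\exp(k^c)$.

Add $k-k_0$ new parts, and begin the stream with one additional blank element in each of the $k$ parts. The instance now has rank $k$ and at most $k+kN^{TL}\le kN^{1/c}$ elements.

Every element has value at most $Tw_e\le T^2q^{-J}/k_0$. Suppose that the algorithm's memory is $m\le ckN$. By Lemma 4.5, the values of the lucky elements in its output have expected sum $O_\varepsilon(c)$. This is at most $\eta T$ if $c$ is small enough. By Lemma 4.4 and subadditivity, the expected value of the output is at most $(\rho+10\eta)T$.

To make the objective unweighted, replace the feature space by $O_\varepsilon(k\log N)$ independent samples from it, rescaled to total measure $T$. The catalogue has $N^{O_\varepsilon(k)}$ independent sets. By Hoeffding's inequality, some choice of samples changes each of their values by at most $\eta T$. Lemma 4.5 does not depend on the objective.

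For the sampled objective, the output thus has expected value at most $(\rho+11\eta)T$. By Lemma 4.2, the optimum has expected value at least $(1-8\eta)T$. Since
$$\rho+11\eta<(\rho+\varepsilon)(1-8\eta),$$
the algorithm fails to achieve $\rho+\varepsilon$ on some stream in the support of our distribution. ∎

## 5 Single-Pass Algorithm for Non-Monotone Functions

In this section we prove Theorem 1.2. Apart from $\alpha$, $\rho$ and the notation of Section 2, symbols are defined anew.

### 5.1 The algorithm

Algorithm 2 is a variant of the algorithms of [10]. It has an integer parameter $m\ge2$, and it uses
$$c=e^{\alpha/m},\qquad L=1+\lceil3\log_cm\rceil .$$
Note that $c^{-m}=\rho$ and $1<\alpha\le m(c-1)\le\alpha+2/m$.

The algorithm maintains a cutoff $b$, and an independent set $A_i$ for each integer *level* $i\ge b$. Every element $u$ of $A=\bigcup_iA_i$ is stored together with a weight $w_u>0$. These data define a vector $a$ that is zero outside $A$ and satisfies
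$$a_u=\frac1{m\,w_u}\sum_{i\ge b\,:\,u\in A_i}c^i\qquad\text{for }u\in A.$$

> **Algorithm 2: Single pass for non-negative submodular functions**
>
> Start with $b=-\infty$ and all sets $A_i$ empty. For every arriving element $u$:
>
> 1. Set $w_u=\partial_uF(a)$. Call a level $i\ge b$ *free* if $A_i\cup\{u\}$ is independent.
> 2. Find the largest free level $j$ for which $\sum_{\text{free }i\le j}c^i\le w_u$. If there is none, discard $u$ and skip Lines 3 and 4.
> 3. Add $u$ to $A_i$ for every free level $i\le j$.
> 4. Let $h$ be the largest integer with $\sum_{i\ge h}|A_i|\ge k$. Set $b=h-L$, and delete all sets $A_i$ with $i<b$.
>
> At the end, return an independent subset of $A$ of maximum value.

The first stored element enters infinitely many levels, but Line 4 immediately deletes all but finitely many of them. If no element is ever stored, then all marginal values are non-positive and the empty set is optimal. We exclude this case from now on.

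We assume that $F$ is evaluated exactly, which takes exponential time. As usual, sampling avoids this. With $\operatorname{poly}(i,k,m)$ samples, the weight of the $i$-th element can be estimated within $f(\mathrm{OPT})/(mi^2)$, with failure probability at most $1/(mi^2)$. This changes the guarantee by $O(1/m)$.

### 5.2 Analysis of Algorithm 2

We begin with the basic invariants.

**Observation 5.1.** *The cutoff $b$ never decreases, and $A_{i+1}\subseteq\operatorname{span}(A_i)$ for all $i\ge b$. Moreover, $\sum_i|A_i|\le(L+2)k$ after Line 4.*

*Proof.* Levels $i\ge h$ are not deleted, so $h$ never decreases. An element that is added to $A_{i+1}$ is either already spanned by $A_i$ or added to $A_i$ as well. Finally, each of the levels $b,\dots,h$ contains at most $k$ elements, and the higher levels contain fewer than $k$ in total. ∎

This proves the memory bound. It also shows that every level above a free level is free.

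From now on, $a$, $b$, $A_i$ and $A$ denote final values. Let $\bar a_u$ be the value of $a_u$ just after Line 3 is executed for $u$, and set $\bar a_u=0$ if $u$ is discarded on arrival. Line 2 ensures that $\bar a_u\le1/m$.

The next lemma shows that the weights control $F$ from both sides.

**Lemma 5.2.**

*(i) If $0\le z\le a$, then $F(z)\ge w\cdot z$.*

*(ii) If $0\le z\le\bar a$, then $F(z\oplus y)\ge F(\bar a\oplus y)-w\cdot(\bar a-z)$ for every $y$ with coordinates in $[0,1]$.*

*Proof.* Let $a^u$ be the vector that the algorithm has when $u$ arrives. It is supported on the elements that precede $u$, and on these elements $a\le a^u\le\bar a$.

For (i), raise the coordinates from $0$ to $z$ in order of arrival. While coordinate $u$ is raised, the other coordinates are at most those of $a^u$. So the derivative is at least $w_u$.

For (ii), raise the coordinates from $z$ to $\bar a$ in order of arrival. While coordinate $u$ is raised, the other coordinates are at least those of $a^u$. So the derivative of $F(\,\cdot\oplus y)$ is at most $(1-y_u)w_u$. This is at most $w_u$, because $w_u>0$ whenever $\bar a_u>0$. ∎

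For an independent set $T\subseteq A$, define
$$n_i(T)=\operatorname{rank}(A_i\cup T)-|T|,\qquad W_T=\frac1m\sum_{i\ge b}c^i\,n_i(T),\qquad W=W_\varnothing=w\cdot a .$$
Note that $W_T\le W$. The next lemma is the construction of [10], carried out after contracting $T$.

**Lemma 5.3.** *There is a vector $0\le z_T\le a$ with $z_T+\mathbf 1_T\in P_M$ and $w\cdot z_T\ge(1-\rho)W_T$.*

*Proof.* For each residue class modulo $m$, start from $T$ and scan the levels $i\ge b$ of that class from the top down. At level $i$, add a maximal set $B_i\subseteq A_i$ of new elements that keeps the current set independent. By Observation 5.1, the current set then has size $\operatorname{rank}(A_i\cup T)$. Hence $|B_i|=n_i(T)-n_{i+m}(T)$. Let
$$z_T=\sum_{i\ge b}\ \sum_{u\in B_i}\frac{c^i}{m\,w_u}\,\mathbf 1_{\{u\}}\le a .$$

Since $c^i\le w_u$ for $u\in A_i$, the vector $z_T+\mathbf 1_T$ is at most the average of the $m$ independent sets just built. It therefore lies in $P_M$. Furthermore,
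$$w\cdot z_T=\frac1m\sum_{i\ge b}c^i\bigl(n_i(T)-n_{i+m}(T)\bigr)\ge(1-c^{-m})W_T=(1-\rho)W_T.\qquad∎$$

Lemmas 2.2, 5.2(i) and 5.3 give
$$(1-\rho)W\le F(z_\varnothing)\le f(\mathrm{OPT}),\tag{1}$$
so $W\le2f(\mathrm{OPT})$.

From now on, let $T=\mathrm{OPT}\cap A$ be the stored part of the optimum. We next charge the rest of the optimum to $W_T$.

**Lemma 5.4.** *We have $w\cdot(\bar a-a)\le W/m$ and*
$$F(\bar a\oplus\mathbf 1_T)\ge(1-7/m)f(\mathrm{OPT})-\alpha W_T .$$

*Proof.* By Line 4, $mW\ge kc^{b+L}\ge km^3c^{b+1}$. Thus $kmc^{b+1}\le W/m$. Every deleted level had at most $k$ elements, so
$$w\cdot(\bar a-a)\le\frac km\sum_{i<b}c^i\le kc^b\le\frac Wm .$$

We claim that every $u\notin A$ satisfies
$$w_u^+\le mc^{b+1}+(c-1)\sum_{i\ge b\,:\,u\in\operatorname{span}(A_i)}c^i.\tag{2}$$

Suppose first that $u$ was stored and later deleted. Its top level $j$ is then below $b$. Level $j+1$ was free when $u$ arrived, so Line 2 gives
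$$w_u<\sum_{i\le j+1}c^i\le\frac{c^{b+1}}{c-1}\le mc^{b+1}.$$

Suppose next that $u$ was discarded on arrival, and that $w_u>0$. Then there was a lowest free level $j$, and $w_u<c^j$. If $j\le b$, then (2) follows. Otherwise, the sets $A_b,\dots,A_{j-1}$ all span $u$, and (2) follows from $c^j=c^b+(c-1)\sum_{i=b}^{j-1}c^i$.

The set $\mathrm{OPT}$ is independent and contains $T$. So at most $n_i(T)$ elements of $\mathrm{OPT}\setminus T$ are spanned by $A_i$. Summing (2) over $\mathrm{OPT}\setminus T$ gives
$$\sum_{u\in\mathrm{OPT}\setminus T}w_u^+\le\frac Wm+m(c-1)W_T\le\alpha W_T+\frac{6f(\mathrm{OPT})}m .$$

Finally, Lemma 2.1 and submodularity give
$$(1-1/m)f(\mathrm{OPT})\le F(\bar a\oplus\mathbf 1_{\mathrm{OPT}})\le F(\bar a\oplus\mathbf 1_T)+\sum_{u\in\mathrm{OPT}\setminus T}w_u^+ .$$
Combining the last two displays proves the lemma. ∎

*Proof of the first part of Theorem 1.2.* Let $v$ be the value of the output. The vectors $z_\varnothing$ and $z_T\oplus\mathbf 1_T$ lie in $P_M$ and are supported on $A$. By Lemma 2.2, $v$ is at least the multilinear value of each of them.

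The first vector gives $v\ge(1-\rho)W$, by (1). For the second, Lemmas 5.2(ii), 5.3 and 5.4 give
$$\begin{aligned}v&\ge F(\bar a\oplus\mathbf 1_T)-w\cdot\bar a+w\cdot z_T\\ &\ge(1-9/m)f(\mathrm{OPT})-\alpha W_T-W+(1-\rho)W_T\\ &\ge(1-9/m)f(\mathrm{OPT})-(\alpha+\rho)W .\end{aligned}$$
The last step uses $\alpha>1-\rho$ and $W_T\le W$. Substituting $W\le v/(1-\rho)$ yields
$$(1-9/m)f(\mathrm{OPT})\le\frac{1+\alpha}{1-\rho}\,v=\frac v\rho .$$
Choosing $m=\lceil9/\varepsilon\rceil$ completes the proof, with $O(k\varepsilon^{-1}\log\varepsilon^{-1})$ stored elements. ∎

### 5.3 Polynomial Running Time

We now replace the exhaustive search by measured continuous greedy [11], combined with Feldman's distortion for linear terms [9].

For $y\in[0,1]^A$, let $G(y)=F(a\oplus y)$. This is the multilinear extension of a non-negative submodular function. Lemmas 5.2 and 5.4 give
$$G(0)\ge W,\qquad G(\mathbf 1_T)\ge(1-9/m)f(\mathrm{OPT})-\alpha W_T.\tag{3}$$

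Let $\lambda=0.44$, and consider the polytope
$$\mathcal Q=\{(x,z):x\in[0,1]^A,\ 0\le z\le a,\ \lambda x+z\in P_M\}.$$
Linear functions can be optimized over $\mathcal Q$ in polynomial time, because $P_M$ has a polynomial-time separation oracle. By Lemma 5.3, $\mathcal Q$ contains the point $(\mathbf 1_T,z^*)$, where $z^*=\lambda z_T+(1-\lambda)z_\varnothing$.

Start from $y(0)=0$. At each time $t\in[0,\lambda]$, choose $(x(t),z(t))\in\mathcal Q$ to maximize
$$e^{t-\lambda}\sum_{u\in A}x_u\,(1-y_u(t))\,\partial_uG(y(t))+\frac{w\cdot z}\lambda ,$$
and increase each $y_u$ at rate $x_u(t)(1-y_u(t))$. At the end, let $y=y(\lambda)$, and let $z$ be the time average of $z(t)$. Then $z\oplus y\le z+y\in P_M$, and we round $z\oplus y$ using Lemma 2.2.

We analyze this process in continuous time. The first and second derivatives of $G$ are bounded in absolute value by $O(|A|)f(\mathrm{OPT})$. So the usual discretization and sampling, as in [11], give a polynomial-time implementation with additive loss at most $f(\mathrm{OPT})/m$.

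*Proof of the second part of Theorem 1.2.* At all times, $\|y(t)\|_\infty\le1-e^{-t}$. By submodularity and Lemma 2.1,
$$\sum_{u\in T}(1-y_u(t))\,\partial_uG(y(t))\ge G(y(t)\oplus\mathbf 1_T)-G(y(t))\ge e^{-t}G(\mathbf 1_T)-G(y(t)).$$
Comparing the chosen point of $\mathcal Q$ with $(\mathbf 1_T,z^*)$ therefore gives
$$\frac d{dt}\bigl[e^{t-\lambda}G(y(t))\bigr]+\frac{w\cdot z(t)}\lambda\ge e^{-\lambda}G(\mathbf 1_T)+\frac{w\cdot z^*}\lambda .$$
Integrating over $[0,\lambda]$, we obtain
$$G(y)+w\cdot z\ge e^{-\lambda}G(0)+\lambda e^{-\lambda}G(\mathbf 1_T)+w\cdot z^*.\tag{4}$$

The vector $\bar a$ has the form $a\oplus d$ with $\|d\|_\infty\le1/m$. Hence $F(\bar a\oplus y)\ge(1-1/m)G(y)$, by Lemma 2.1. Lemmas 5.2(ii) and 5.4 now give
$$F(z\oplus y)\ge(1-1/m)\bigl(G(y)+w\cdot z\bigr)-(1+1/m)W .$$

Substitute (3), (4) and Lemma 5.3 into this inequality. Up to an additive error of $O(f(\mathrm{OPT})/m)$, the value $F(z\oplus y)$ is at least
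$$\lambda e^{-\lambda}f(\mathrm{OPT})+\bigl[e^{-\lambda}-1+(1-\lambda)(1-\rho)\bigr]W-\lambda\bigl[\alpha e^{-\lambda}-(1-\rho)\bigr]W_T .$$

For $\lambda=0.44$, the coefficient of $W$ exceeds $0.026$, and the coefficient of $W_T$ exceeds $-0.025$. Since $W_T\le W$, these two terms have a non-negative sum. Finally, $\lambda e^{-\lambda}>0.2833$, so a sufficiently large constant $m$ gives a guarantee of $0.283$. ∎
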